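\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\newcommand{\lead}[1]{\medskip\noindent\textbf{#1}}

\title{\textbf{Hardness of Finding Sparse Vectors, within\\ Quasi-Polylogarithmic Factors of the Trivial Bound}}
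\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the sparsest nonzero vector in a subspace of $\F^N$ can be approximated. Over the reals, Bhattiprolu, Guruswami, Lee and Ren ruled out every constant factor, and also the factor $N^{c/\log\log N}$ if NP has no randomized subexponential algorithms. Hair and Sahai recently proved NP-hardness within $N^{1-\eps}$, for each fixed $\eps>0$ and over every field. The best known algorithm achieves $O(N/\log N)$.

We close most of the remaining gap. Unless NP has deterministic subexponential algorithms, no polynomial-time algorithm achieves the factor $N/2^{c(\log\log N)^4}$. Unless NP has quasipolynomial algorithms, none achieves $N/2^{(\log N)^\eps}$. One deterministic reduction serves all fields, and its YES instances have Boolean solutions. It follows that the Euclidean shortest vector problem is hard within $\sqrt N/2^{c(\log\log N)^4}$ under the first assumption, and there are corresponding results for the other $\ell_p$ norms and for the nearest codeword and closest vector problems.

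The main tool is a gluing lemma. It shows that sparse signed measures on suitable quotients of a vector space, if pairwise consistent, are exactly the marginals of a single sparse measure. Because the conclusion is exact, the lemma can be applied recursively, until each table in the reduction is barely larger than the sparsity it has to withstand.
\end{abstract}

\section{Introduction}

Write $\|x\|_0$ for the number of nonzero entries of a vector $x$. Given an integer matrix $M$ with $N$ columns, the minimum distance problem over a field $\F$, or MDP($\F$), asks for
\[
\min\{\|x\|_0 \;:\; x\in\F^N\setminus\{0\},\ Mx=0\}.
\]
Over a finite field this is the distance of the code with parity-check matrix $M$. Over $\R$ it is the problem of finding the sparsest vector in a subspace. Replacing the subspace by a lattice, and the weight by the $\ell_p$ (quasi)norm, gives the shortest vector problem SVP$_p$.

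Any nonzero vector in the kernel is an $N$-approximation for MDP, and the factor $O(N/\log N)$ can be achieved in randomized polynomial time~\cite{BK02}. Our main result is that the trivial factor cannot be improved by more than a quasi-polylogarithmic amount.

\begin{theorem}\label{thm:mdp}
Consider inputs consisting of an integer $s$ and a $\{0,\pm1\}$-matrix $M$ with $N$ columns and at most three nonzero entries in each row and column. No polynomial-time algorithm separates the cases
\begin{compactitem}[]
\item (YES) some nonzero $x\in\{0,1\}^N$ has $Mx=0$ over $\Z$ and $\|x\|_0\le s$;
\item (NO) for every field $\F$, every nonzero $x\in\F^N$ with $Mx=0$ has $\|x\|_0\ge\gamma s$,
\end{compactitem}
\smallskip
\begin{compactenum}[(a)]
\item for $\gamma=N^{1-\eps}$ and any fixed $\eps>0$, if $\mathsf P\ne\NP$;
\item for $\gamma=N/2^{(\log N)^\eps}$ and any fixed $\eps>0$, if $\NP\not\subseteq\DTIME(2^{\log^{O(1)}n})$;
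\item for $\gamma=N/2^{c(\log\log N)^4}$ and some constant $c$, if $\NP\not\subseteq\bigcap_{\delta>0}\DTIME(2^{n^\delta})$.
\end{compactenum}
\end{theorem}

Under the randomized versions of these three assumptions, Bhattiprolu, Guruswami, Lee and Ren~\cite{BGLR25} obtained over $\R$ every constant factor, $2^{\log^{1-\eps}N}$, and $N^{c/\log\log N}$, respectively. The best previous result is due to Hair and Sahai~\cite{HS26b}, who prove deterministic NP-hardness within $N^{1-\eps}$ for each fixed $\eps>0$, over all fields at once. The factor in (a) is therefore theirs, and we list it only because it comes from the same proof. Our contribution is (b) and (c). They reduce the distance from the trivial bound from $N^\eps$ to $2^{(\log N)^\eps}$ and to $2^{O((\log\log N)^4)}$. Since the reduction is deterministic, the theorem also holds for randomized algorithms under the randomized assumptions.

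The same improvement carries over to lattices.

\begin{theorem}\label{thm:svp}
Let $p>0$ be rational or $\infty$, and let $\rho=\max\{1/p,1/2\}$. No polynomial-time algorithm, given a full-rank lattice $L\subseteq\Z^N$ and an integer $R$, separates the cases
\begin{compactitem}[]
\item (YES) some nonzero $x\in L$ has $\|x\|_p\le R$;
\item (NO) every nonzero $x\in L$ has $\|x\|_p\ge\gamma R$,
\end{compactitem}
\smallskip
\noindent for $\gamma=N^{\rho-\eps}$, $\gamma=N^\rho/2^{(\log N)^\eps}$ and $\gamma=N^\rho/2^{c_p(\log\log N)^4}$, under the assumptions in (a), (b) and (c) of Theorem~\ref{thm:mdp} respectively. Here $\eps>0$ is arbitrary and $c_p$ depends only on $p$.
\end{theorem}

For $p\ge1$ the first factor is again that of~\cite{HS26b}. For $p=2$ the last factor is quasi-polylogarithmically close to $C\sqrt N$, where the problem lies in $\mathsf{coNP}$~\cite{AR05}. Appendix~\ref{app:ncp} gives the same factors for the nearest codeword and closest vector problems.

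\lead{The Underlying Reduction.}
Both theorems follow from one unconditional statement, in which the soundness threshold $K$ is a free parameter. The size of a formula is its number of variables plus its number of clauses.

\begin{theorem}\label{thm:red}
There are positive integers $c_0,\kappa_0$ and a deterministic algorithm with the following behavior. Its input is a 3-CNF formula $\Phi$ of size $n$ and a number $K=2^\kappa$, with $\kappa\ge\kappa_0$ an integer. Put
\[
\Lambda=2^{c_0(\lceil\log n\rceil+\lceil\log\kappa\rceil^4)} .
\]
In time $\poly(n,K)$ it outputs an integer $1\le s\le\Lambda$ and a $\{0,\pm1\}$-matrix $M$ with $N=\Lambda K$ columns and at most three nonzero entries in each row and column, such that:
\begin{compactitem}
\item if $\Phi$ is satisfiable, then some $x\in\{0,1\}^N$ has $Mx=0$ over $\Z$ and $\|x\|_0=s$;
\item if $\Phi$ is unsatisfiable, then for every abelian group $G$, every nonzero $x\in G^N$ with $Mx=0$ has $\|x\|_0>K$.
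\end{compactitem}
\end{theorem}

\lead{Optimality.}
The gap problem with $\gamma=N/\tau>1$ can be solved in time $N^{O(\tau)}$. If $s>\tau$, it suffices to test whether the kernel is trivial, and otherwise one can try all supports of size $s$. Hair and Sahai~\cite[Observation 1.7]{HS26b} use this to show that, under the assumption in (c), no polynomial-time reduction gives $N^{1-o(1)}$. By the same argument no quasipolynomial-time reduction gives $N/2^{(\log N)^{o(1)}}$, since then $\tau=n^{o(1)}$. In this sense part (b) is optimal.

\lead{Overview of Reduction.}
Start with one table that has an entry for each assignment $x\in\F_2^n$, and force the entries of the unsatisfying assignments to be zero. A nonzero table exists exactly when the formula is satisfiable, but the table has exponential size. We view it as a signed measure on $\F_2^n$ and replace it by its marginals on a small number of quotient spaces, with linear equations saying that these marginals agree with each other.

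The danger is cancellation: a measure on one quotient might be invisible from all the others. We prevent this by taking the quotients from a lossless condenser, so that in any set of at most $K$ points, most points remain distinct in most quotients. Our gluing lemma then shows that every consistent family of total weight at most $K$ is the family of marginals of one measure. The new system is thus equivalent to the old one for all vectors of weight at most $K$, and we may repeat the replacement on each of its tables.

We use two kinds of rounds. The first is based on three-fold tensor products and takes tables indexed by $D$ bits to tables indexed by $D^{4/5}$ bits. It brings $D$ down to $\kappa^{12}$ at a total cost of $\poly(n)$. The second divides out small subspaces and shrinks the excess $D-\kappa$ by a constant factor. After $O(\log\kappa)$ such rounds, each table has only $K\cdot\poly(\kappa)$ entries.

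\lead{A Brief History.}
Constant-factor hardness of MDP over finite fields is due to Dumer, Micciancio and Sudan~\cite{DMS03} and was derandomized by Cheng and Wan~\cite{CW12}. For SVP$_2$ it is due to Khot~\cite{Kho05} and was derandomized by Wan~\cite{Wan26}. These works, like~\cite{BGLR25}, amplify a fixed gap by forms of tensoring, which do not give polynomial factors. In 2026, polynomial factors were obtained for the closest vector and nearest codeword problems by OpenAI, and with optimal exponents by Song; see the exposition~\cite{Gao26}. Hair and Sahai then obtained polynomial factors for SVP$_p$ with $p>2$~\cite{HS26a}, and finally the optimal exponents for SVP and MDP~\cite{HS26b}.

\lead{Relation to Earlier Techniques.}
Signed tables with consistent marginals are the super-assignments of Dinur, Kindler, Raz and Safra~\cite{DKRS03}, who also shrink their tables by recursion. The closest work to ours is~\cite{HS26b}. As described in Section 2 of that paper, it places such tables on points, lines and planes, controls cancellation with the expansion bound of Kalev and Ta-Shma~\cite{KT22}, and follows one label through unique matches to recover an assignment. Our gluing lemma also uses lossless expansion and unique matches. The lifting step for tensors is in the spirit of tests for product codes~\cite{BS06}.

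What we add is the exact and composable form of gluing, and the second kind of round. Both are needed for the new factors. The algebraic condensers of~\cite{GUV09,KT22} output about $(1+\alpha)\kappa$ bits using $\kappa^{\Theta(1/\alpha)}$ seeds or more, and with these parameters the combined loss is at least $2^{\Omega(\sqrt\kappa)}$. Condensers built from extractors waste only $O(\log D)$ output bits, but they use $2^{O(\log^3D)}$ seeds. Exact gluing lets us postpone them until $D\le\poly(\kappa)$, where this is affordable.

\lead{Towards Polylogarithmic Factors.}
We do not reach $N/\poly(\log N)$. The exponent $4$ in part (c) comes from $O(\log\kappa)$ rounds, each with seed length $O(\log^3\kappa)$. Explicit linear extractors with logarithmic seed length and logarithmic entropy loss would lower it to $2$. Going further seems to require fewer rounds.

\section{Preliminaries and Proof Overview}

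Logarithms are to base two, and implied constants are absolute unless we say otherwise. Indices under an expectation are uniform and independent.

\subsection{Measures and Diagrams}

Let $G$ be an abelian group. A \emph{measure} on a finite set $X$ is any function $\mu:X\to G$. Its \emph{weight} is $\|\mu\|_0=|\supp\mu|$. For $\varphi:X\to Y$, the pushforward is $(\varphi_*\mu)(y)=\sum_{\varphi(x)=y}\mu(x)$.

Now let $X$ be a finite vector space over $\F_2$ and $W$ a subspace. We write $\mu/W$ for the pushforward of $\mu$ to $X/W$, and $S/W$ for the image of a set $S$. We use the same notation for measures and sets on $X/W'$ when $W'\subseteq W$, and we denote points of a quotient by their representatives.

\begin{definition}[Diagram]
A \emph{diagram} has a finite set of nodes $v$, each carrying a finite $\F_2$-space $X_v$, and constraints of two types:
\begin{compactitem}
\item \emph{arrows} $(u,v,\varphi)$, with $\varphi:X_u\to X_v$ linear;
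\item \emph{clauses} $(v,F,b)$, with $F:X_v\to\F_2^3$ linear and $b\in\F_2^3$.
\end{compactitem}
Its \emph{size} is the number of nodes and constraints, and its \emph{width} is $\max_v\dim X_v$.

A \emph{labeling} is a choice of $x_v\in X_v$ such that $\varphi(x_u)=x_v$ for each arrow and $F(x_v)\ne b$ for each clause. A \emph{$G$-solution} is a choice of measures $\mu_v:X_v\to G$ such that $\varphi_*\mu_u=\mu_v$ for each arrow and $\mu_v$ vanishes on $F^{-1}(b)$ for each clause. Its weight is $\sum_v\|\mu_v\|_0$.
\end{definition}

Spaces are given with bases, and maps by matrices. A formula $\Phi$ of size $n$ defines a diagram $\cD_\Phi$ of size at most $n+1$ and width at most $n$. It has one node, carrying the space of assignments, and one clause for each clause of $\Phi$. A satisfying assignment is a labeling. Conversely, every point in the support of a $G$-solution is a satisfying assignment.

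\begin{definition}[Simulation]
A diagram $\cD'$ \emph{$K$-simulates} $\cD$ if:
\begin{compactitem}
\item whenever $\cD$ has a labeling, so does $\cD'$;
\item for every $G$, whenever $\cD'$ has a nonzero $G$-solution of weight at most $K$, so does $\cD$.
\end{compactitem}
\end{definition}

Simulation is transitive. Our plan is to simulate $\cD_\Phi$ by a small diagram of width close to $\log K$, and then write out the equations that define its solutions.

It helps to make all constraints simple. Call a linear map on $\F_2^D$ \emph{elementary} if it is the identity, a transvection $x_i\leftarrow x_i+x_j$ with $i\neq j$, or an erasure $x_j\leftarrow0$.

\begin{lemma}[Normal Form]\label{lem:normal}
Let $D\ge3$. Given a diagram of size $z$ and width at most $D$, one can compute in time $\poly(z,D)$ a diagram of size $O(zD^2)$ that $K$-simulates it for every $K$, and in which:
\begin{compactenum}[(i)]
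\item every node carries $\F_2^D$, every arrow is elementary and joins two distinct nodes, and every clause depends only on the first three coordinates;
\item every node takes part in at most three constraints, at most one of which is not an identity arrow.
\end{compactenum}
\end{lemma}

The proof is routine and appears in Appendix~\ref{app:normal}.

\subsection{Lossless Lists}

We describe linear lossless condensers by their kernels.

\begin{definition}[Lossless List]
A list $(W_j)_{j\in[q]}$ of subspaces of $X$ is \emph{$(K,\eps)$-lossless} if
\[
\E_j|S/W_j|\ge(1-\eps)|S|\qquad\text{for every $S\subseteq X$ with $|S|\le K$.}
\]
Its \emph{length} is $q$ and its \emph{codimension} is $\max_j\dim X/W_j$.
\end{definition}

A point of $S$ is \emph{isolated modulo $W$} if no other point of $S$ is congruent to it. A congruence class with $t\ge2$ points of $S$ has $t\le2(t-1)$, so
\begin{equation}\label{eq:iso}
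\#\{\text{points of $S$ not isolated modulo $W$}\}\le2\,(|S|-|S/W|).
\end{equation}
The mass at an isolated point of $\supp\mu$ survives unchanged in $\mu/W$. This is how losslessness prevents cancellation.

\begin{fact}\label{fact:lossless}
Let $(W_j)$ be a $(K,\eps)$-lossless list in $X$, with $\eps<1/2$.
\begin{compactenum}[(i)]
\item If $\|\mu\|_0\le K$ and $\mu/W_j=0$ for all $j$, then $\mu=0$.
\item If $U$ is a subspace with $|U|\le K$, then $\Pr_j[U\cap W_j\ne0]\le2\eps$.
\item If $U$ is a subspace, $S\subseteq X/U$, and $|S||U|\le K$, then $\E_j|S/(U+W_j)|\ge(1-\eps)|S|$.
\item The list remains $(K,\eps)$-lossless if each $W_j$ is replaced by a subspace of itself.
\item For $B\ge1$, the list $(W_j^{\oplus B})$ in $X^{\oplus B}$ is $(K,2\eps B)$-lossless.
\end{compactenum}
\end{fact}

We prove this in Appendix~\ref{app:lossless}.

\section{PCP-Free Deterministic Reduction for MDP and SVP}

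\subsection{Narrow Diagrams}

The reduction rests on the following theorem, which we prove in Sections~\ref{sec:glue} and~\ref{sec:schemes}.

\begin{theorem}[Width Reduction]\label{thm:narrow}
There is a constant $\kappa_0\geq 3$ such that the following holds for every $K=2^\kappa$ with $\kappa\ge\kappa_0$ an integer. Every diagram of size $z$ and width at most $D$, where $D\ge 2$, is $K$-simulated by a diagram of width $\kappa+O(\log\kappa)$ and size $z\cdot D^{O(1)}\cdot2^{O(\log^4\kappa)}$. This diagram can be computed deterministically in time $\poly(z,D)\cdot2^{O(\log^4\kappa)}$.
\end{theorem}

\subsection{Reduction}\label{sec:reduction}

\noindent\textbf{Input.} A 3-CNF formula $\Phi$ of size $n$, and $K=2^\kappa$.

\lead{Output Matrix.}
Apply Theorem~\ref{thm:narrow} to $\cD_\Phi$, and then apply Lemma~\ref{lem:normal}. We get a diagram $\cD$ that $K$-simulates $\cD_\Phi$. All its nodes carry $\F_2^D$ for some $D=\kappa+O(\log\kappa)$, and it has $s\le n^{O(1)}2^{O(\log^4\kappa)}$ nodes. For $c_0$ large enough, $s\le\Lambda$ and $s\,2^D\le\Lambda K$.

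Introduce a variable $\mu_v(y)$ for each node $v$ and each $y\in\F_2^D$, with the equations
\begin{align*}
\mu_v(y)-\sum_{y'\in\varphi^{-1}(y)}\mu_u(y')&=0&&\text{for each arrow $(u,v,\varphi)$ and each $y$},\\
\mu_v(y)&=0&&\text{for each clause $(v,F,b)$ and each $y\in F^{-1}(b)$}.
\end{align*}
Add dummy variables, each set to zero by its own equation, until there are $N=\Lambda K$ variables. Let $M$ be the coefficient matrix. The running time is $\poly(n,K)$.

\subsection{Analysis}

The fibers of an elementary map have at most two points, so each row of $M$ has at most three nonzero entries. A variable $\mu_v(y)$ occurs in at most one equation for each constraint at $v$, so the same is true of each column. Arrows join distinct nodes, so all entries lie in $\{0,\pm1\}$.

\lead{Completeness.}
If $\Phi$ is satisfiable, then $\cD$ has a labeling $(x_v)$. Set $\mu_v(x_v)=1$ for each $v$, and set all other variables to zero. This Boolean vector has weight $s$ and satisfies the equations over $\Z$.

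\lead{Soundness.}
A nonzero vector of weight at most $K$ in the kernel of $M$ over $G$ is a nonzero $G$-solution of $\cD$ of the same weight. Then $\cD_\Phi$ has a nonzero $G$-solution, so $\Phi$ is satisfiable. This proves Theorem~\ref{thm:red}.

\begin{proof}[Proof of Theorem~\ref{thm:mdp}]
Theorem~\ref{thm:red} gives the gap $K/s\ge N/\Lambda^2$, where $\log\Lambda=O(\log n+\log^4\kappa)$ and $\kappa\le\log N$. We may assume that $n$ is large.
\begin{compactenum}[(a)]
\item Take $\kappa=\lceil C\log n\rceil$ with $C=C(\eps)$ large. Then $\Lambda^2\le N^\eps$, and the reduction runs in polynomial time.
\item Take $\kappa=\lceil(\log n)^{2/\eps}\rceil$. Then $\log\Lambda=O(\log n)=O(\kappa^{\eps/2})$, so $\Lambda^2\le2^{(\log N)^\eps}$. The running time is $2^{\log^{O(1)}n}$.
\item Take $\kappa=\lceil2^{(\log n)^{1/4}}\rceil$. Then $\log\Lambda=O(\log^4\kappa)=O((\log\log N)^4)$. The running time is $2^{n^{o(1)}}$.
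\end{compactenum}
In each case, a polynomial-time algorithm for the gap problem would decide 3-SAT within a time bound of the same form, contradicting the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:svp}]
Let $p'=\min\{p,2\}$ and $Q=K^{\lceil1/p'\rceil}$. Define the full-rank lattice
\[
L=\{x\in\Z^N: Mx\equiv0\pmod Q\},
\]
whose basis can be computed using the Hermite normal form. If $\Phi$ is satisfiable, $L$ contains a Boolean vector of weight $s$. Suppose $\Phi$ is unsatisfiable, and let $x\in L$ be nonzero. If $x\not\equiv0\pmod Q$, then Theorem~\ref{thm:red} with $G=\Z/Q\Z$ shows that $x$ has more than $K$ nonzero entries. Otherwise some entry has absolute value at least $Q$. In both cases $\|x\|_{p'}\ge K^{1/p'}$.

For $p\le2$, output $L$ and $R=\lceil s^{1/p}\rceil$. The gap is at least $\frac12(K/s)^{1/p}$.

For $p>2$ we use a Hadamard matrix, a device that also appears in~\cite{HS26a}. Since $N$ is a power of two, there is an explicit $H\in\{\pm1\}^{N\times N}$ with $H^TH=N\cdot\Id$. Output $HL$ and $R=\lceil sN^{1/p}\rceil$. If $x$ is Boolean of weight $s$, then $\|Hx\|_p\le sN^{1/p}$. In the NO case, every nonzero $x\in L$ satisfies
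\[
\|Hx\|_p\ge N^{1/p-1/2}\|Hx\|_2=N^{1/p}\|x\|_2\ge N^{1/p}\sqrt K .
\]
The gap is at least $\sqrt K/(2s)$.

So for every $p$ the gap is at least $N^\rho/\Lambda^{C_p}$ for a constant $C_p$. Choose $\kappa$ as in the previous proof.
\end{proof}

\section{Gluing Sparse Measures}\label{sec:glue}

This section identifies two properties of a family of quotients that allow it to replace the whole space, and uses them to perform one round of width reduction.

\subsection{Atlases}

\begin{definition}[Atlas]\label{def:atlas}
A \emph{$K$-atlas} of $X$ of length $q$ consists of three lists of subspaces $(W^a_j)_{j\in[q]}$, for $a=1,2,3$. We require that, for some $0<\delta\le1/200$, the following hold for every permutation $(a,b,c)$ of $(1,2,3)$ and every $i\in[q]$. Write $A=W^a_i$, $B_j=W^b_j$ and $C_k=W^c_k$.
\begin{itemize}
\item (Isolation) Every $S\subseteq X/A$ with $|S|\le K$ satisfies $\E_{j,k}|S/(A+B_j+C_k)|\ge(1-\delta)|S|$.
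\item (Lifting) Given $y,y_1,\dots,y_q,z_1,\dots,z_q\in X$, call a pair $(j,k)$ \emph{coherent} if
\[
y-y_j\in A+B_j,\qquad y-z_k\in A+C_k,\qquad y_j-z_k\in B_j+C_k .
\]
If at least $(1-6\delta)q^2$ pairs are coherent, then there is $x\in X$ such that $x-y_j\in B_j$ for at least $0.9q$ indices $j$, and $x-z_k\in C_k$ for at least $0.9q$ indices $k$.
\end{itemize}
\end{definition}

A family of measures $\mu^a_j$ on the spaces $X/W^a_j$ is \emph{compatible} if
\[
\mu^a_i/(W^a_i+W^b_j)=\mu^b_j/(W^a_i+W^b_j)\qquad\text{for all $a\ne b$ and all $i,j$.}
\]

\begin{lemma}[Gluing]\label{lem:glue}
Let $(\mu^a_j)$ be a compatible family on a $K$-atlas of $X$, with total weight $w\le K$. Then there is a measure $\mu$ on $X$ with $\|\mu\|_0\le w$ and $\mu/W^a_j=\mu^a_j$ for all $a,j$.
\end{lemma}

\begin{proof}
We induct on $w$. The case $w=0$ is trivial. For $w>0$ we find one point of $X$ that accounts for a support point in most of the measures, and subtract it, as in the decoding of expander codes~\cite{SS96}.

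Choose $(a,i)$ so that $S=\supp\mu^a_i$ is as large as possible. Let $b,c$ be the other two indices, and use the notation $A,B_j,C_k$ of Definition~\ref{def:atlas}. Put $Z_{jk}=A+B_j+C_k$. By compatibility, $\mu^a_i$, $\mu^b_j$ and $\mu^c_k$ have the same pushforward $\nu_{jk}$ on $X/Z_{jk}$.

\lead{Choosing a point of $S$.}
Say that $(j,k)$ is \emph{good} for $y\in S$ if $y$ is isolated in $S$ modulo $Z_{jk}$, and each of $\supp\mu^b_j$ and $\supp\mu^c_k$ has exactly one point in $y+Z_{jk}$.

Fix $(j,k)$ and let $e=|S|-|S/Z_{jk}|$. By \eqref{eq:iso}, at least $|S|-2e$ points of $S$ are isolated. Their images are distinct points of $\supp\nu_{jk}$, so each image has a preimage in $\supp\mu^b_j$. Since $|\supp\mu^b_j|\le|S|$, at most $2e$ of these images have more than one such preimage. The same holds for $\mu^c_k$. Hence $(j,k)$ is good for all but at most $6e$ points of $S$.

By (Isolation), the mean of $e$ is at most $\delta|S|$. So there is $y\in S$ for which at least $(1-6\delta)q^2$ pairs are good. Fix this $y$, and let $g=\mu^a_i(y)\ne0$.

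\lead{Good pairs are coherent.}
If exactly one point of $\supp\mu^b_j$ is congruent to $y$ modulo $A+B_j$, let $y_j$ be that point. Otherwise choose $y_j$ arbitrarily. Define $z_k$ in the same way from $\mu^c_k$ and $A+C_k$.

Let $(j,k)$ be good, and let $y'$ and $z'$ be the unique points of $\supp\mu^b_j$ and $\supp\mu^c_k$ in $y+Z_{jk}$. Since $\nu_{jk}(y)=g$, both have mass $g$. The point $y$ is also isolated modulo $A+B_j$, so compatibility gives a point of $\supp\mu^b_j$ congruent to $y$ modulo $A+B_j$. Any such point lies in $y+Z_{jk}$, and so equals $y'$. Thus $y_j=y'$ and $y-y_j\in A+B_j$. Similarly $z_k=z'$ and $y-z_k\in A+C_k$.

Next, $y_j$ is isolated in $\supp\mu^b_j$ modulo $Z_{jk}$, and hence modulo $B_j+C_k$. So some point of $\supp\mu^c_k$ is congruent to $y_j$ modulo $B_j+C_k$. That point lies in $y+Z_{jk}$, so it is $z_k$. Therefore $(j,k)$ is coherent.

\lead{Subtracting a point.}
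Let $x$ be given by (Lifting). At least $(1-6\delta)q\ge0.97q$ indices $j$ occur in a good pair, and these have $\mu^b_j(y_j)=g$. Hence $\mu^b_j(x)=g$ for at least $0.87q$ indices $j$. Likewise $\mu^c_k(x)=g$ for at least $0.87q$ indices $k$.

Subtract the mass $g$ at the image of $x$ from each of the $3q$ measures. The family remains compatible. At least $1.74q$ of the measures lose a support point, and each of the others gains at most one, so the total weight decreases. By induction, the new family comes from a measure of weight at most $w-1$. Adding the mass $g$ at $x$ to that measure gives $\mu$.
\end{proof}

\subsection{One Round of Width Reduction}

To carry the constraints of a diagram over to the quotients, we need atlases that keep a few chosen coordinates visible.

\begin{definition}[Scheme]
A \emph{$K$-scheme} on $\F_2^D$ of length $q$ and width $D'$ consists of a $(2K,1/4)$-lossless list $(U_j)_{j\in[q]}$ and, for each $I\subseteq[D]$ with $|I|\le3$, a $K$-atlas $(W^a_{I,j})$ of length $q$. We require that:
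\begin{compactitem}
\item every $W^a_{I,j}$ has codimension at most $D'$;
\item $W^1_{I,j}\subseteq U_j$, and all vectors of $W^1_{I,j}$ vanish on $I$.
\end{compactitem}
\end{definition}

\begin{lemma}\label{lem:round}
Suppose we are given a diagram of size $z$ and width at most $D$, where $D\ge3$, and a $K$-scheme on $\F_2^D$ of length $q$ and width $D'$. In time $\poly(z,D,q)$ we can compute a diagram of size $O(zD^2q^2)$ and width at most $D'$ that $K$-simulates the given one.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:normal}, call the result $\cD$, and put $X=\F_2^D$. For each node $v$ there is a set $I_v$ of at most three coordinates with the following property: every vector vanishing on $I_v$ is fixed by all arrows leaving $v$ and is sent to zero by all clause maps at $v$. Indeed, at most one constraint at $v$ imposes any condition. A transvection or an erasure needs only its coordinate $j$, and a clause needs $\{1,2,3\}$. Write $W^a_{v,j}$ for $W^a_{I_v,j}$.

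The new diagram $\cD'$ has the following parts.
\begin{compactenum}[1.]
\item For each $v,a,j$, a node $(v,a,j)$ carrying $X/W^a_{v,j}$.
\item For each $v$, each $a<b$ and each $i,j$, a node carrying $X/(W^a_{v,i}+W^b_{v,j})$. It receives the quotient maps from $(v,a,i)$ and $(v,b,j)$.
\item For each arrow $(u,v,\varphi)$ and each $j$, a node carrying $X/U_j$. It receives the quotient map from $(v,1,j)$, and the map $x\mapsto\varphi(x)+U_j$ from $(u,1,j)$.
\item For each clause $(v,F,b)$ and each $j$, the clause $((v,1,j),F,b)$.
\end{compactenum}
The maps in 3 are well defined because $W^1_{u,j},W^1_{v,j}\subseteq U_j$ and $\varphi$ fixes $W^1_{u,j}$ pointwise. The clauses in 4 are well defined because $F$ vanishes on $W^1_{v,j}$. The bounds on size and width are immediate.

\lead{Completeness.}
Given a labeling $(x_v)$ of $\cD$, label the nodes in 1 and 2 by the image of $x_v$. Label the nodes in 3 by the image of $x_v=\varphi(x_u)$. All constraints hold.

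\lead{Soundness.}
Take a nonzero $G$-solution of $\cD'$ of weight at most $K$. For each $v$, the measures at the nodes $(v,a,j)$ are compatible by 2. Lemma~\ref{lem:glue} glues them to a measure $\mu_v$ on $X$, and $\sum_v\|\mu_v\|_0\le K$. Every measure in the given solution is a pushforward of some $\mu_v$, so the $\mu_v$ are not all zero.

For an arrow $(u,v,\varphi)$, the measure $\varphi_*\mu_u-\mu_v$ has weight at most $2K$. By 3 it vanishes modulo every $U_j$. So it is zero by Fact~\ref{fact:lossless}(i).

For a clause $(v,F,b)$, let $\mu'$ be the restriction of $\mu_v$ to $F^{-1}(b)$. This set is a union of cosets of $W^1_{v,j}$, so 4 gives $\mu'/W^1_{v,j}=0$ for every $j$. By Fact~\ref{fact:lossless}(iv) and (i), $\mu'=0$. Thus $(\mu_v)$ is a nonzero $G$-solution of $\cD$ of weight at most $K$.
\end{proof}

\section{Constructing the Schemes}\label{sec:schemes}

\subsection{Preliminaries on Condensers and Extractors}

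We use two known constructions. The first is the expander of Guruswami, Umans and Vadhan, with their parameter $h$ set to $2$.

\begin{theorem}[{\cite[Theorem 3.3]{GUV09}}]\label{thm:guv}
Let $E\in\F_q[T]$ be irreducible of degree $d$, and let $t\ge1$. For $a\in\F_q$ and $f\in\F_q[T]$ of degree less than $d$, put
\[
\Gamma_a(f)=\big((f^{2^i}\bmod E)(a)\big)_{0\le i<t}\in\F_q^t .
\]
Every set $S$ of at most $2^t$ such polynomials satisfies $\sum_{a\in\F_q}|\Gamma_a(S)|\ge(q-(d-1)t)\,|S|$.
\end{theorem}

\begin{corollary}\label{cor:guv}
For $d,t\ge1$ and $0<\eps<1$, one can compute in time $\poly(d,t,1/\eps)$ a $(2^t,\eps)$-lossless list in $\F_2^d$ of length $q\le2dt/\eps$ and codimension at most $t\log q$.
\end{corollary}

\begin{proof}
Let $q$ be the least power of two that is at least $dt/\eps$. In characteristic two, $E$ can be found deterministically in polynomial time~\cite{Sho90}, and each $\Gamma_a$ is $\F_2$-linear, as noted by Cheraghchi~\cite{Che11}. Take the kernels of the maps $\Gamma_a$ restricted to polynomials with coefficients in $\F_2$.
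\end{proof}

The second is Trevisan's extractor~\cite{Tre01} with the parameters of Raz, Reingold and Vadhan~\cite{RRV02}. It is strong, and it is linear when built from a linear code; see~\cite{CDS12,Che11} for this formulation.

\begin{theorem}[\cite{RRV02}]\label{thm:rrv}
Fix $\eta\in(0,1)$. For all integers $L\ge t\ge2$, there are $e=O_\eta(\log^3L)$, an integer $0\le m\le t$ with $t-m=O_\eta(\log^3L)$, and linear maps $\Ext_\sigma:\F_2^L\to\F_2^m$ indexed by $\sigma\in\{0,1\}^e$, each computable in time $\poly(L)$, with the following property. If $Z$ is uniform on a set of at least $2^t$ points, and $\sigma$ is uniform and independent of $Z$, then $(\sigma,\Ext_\sigma(Z))$ is within statistical distance $\eta$ of uniform.
\end{theorem}

An extractor becomes a lossless condenser when a short hash is appended to its output. This idea goes back to~\cite{RR99}; see also~\cite{CRVW02}. We need a linear version that works for all sets up to a given size.

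\begin{lemma}\label{lem:tight}
For $D\ge t\ge2$, one can compute in time $2^{O(\log^3D)}$ a $(2^t,1/400)$-lossless list in $\F_2^D$ of length $2^{O(\log^3D)}$ and codimension at most $t+O(\log D)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:rrv} with $\eta=1/1200$ to the space $\F_2^D\times\F_2^t$. Put $\ell=t-m$ and $b=\ell+2+\lceil\log(D/\eta)\rceil$. For a seed $\sigma$ and $\alpha\in\F_{2^b}$, define
\[
W_{\sigma,\alpha}=\Big\{x\in\F_2^D\;:\;\Ext_\sigma(x,0)=0,\ \ \sum_{i=1}^Dx_i\alpha^{i-1}=0\Big\}.
\]
The length is $2^{e+b}=2^{O(\log^3D)}$, and the codimension is at most $m+b=t+O(\log D)$.

Let $S\subseteq\F_2^D$ be nonempty with $|S|\le2^t$. Choose $T\subseteq\F_2^t$ of size $\lceil2^t/|S|\rceil$, so that $2^t\le|S\times T|\le2^{t+1}$. Call $(\sigma,y)$ \emph{heavy} if $\Ext_\sigma$ sends at least $2^{\ell+2}$ points of $S\times T$ to $y$. Let $\pi$ be the probability that $(\sigma,\Ext_\sigma(Z))$ is heavy, where $Z$ is uniform on $S\times T$. Each heavy pair is at least twice as likely under this distribution as under the uniform one. Hence $\pi-\pi/2\le\eta$, that is, $\pi\le2\eta$.

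For $x\in S$, let $S_{x,\sigma}=\{x'\in S:\Ext_\sigma(x',0)=\Ext_\sigma(x,0)\}$. If $|S_{x,\sigma}|\ge2^{\ell+2}$, then by linearity $(\sigma,\Ext_\sigma(x,u))$ is heavy for every $u\in T$. So this happens with probability at most $2\eta$ over $x\in S$ and $\sigma$.

Otherwise, each other point $x'\in S_{x,\sigma}$ is congruent to $x$ modulo $W_{\sigma,\alpha}$ for fewer than $D$ values of $\alpha$, since a nonzero polynomial of degree less than $D$ has fewer than $D$ roots. Then $x$ fails to be isolated with probability at most $2^{\ell+2}D/2^b\le\eta$. Altogether, the expected number of isolated points is at least $(1-3\eta)|S|$, and isolated points have distinct images.
\end{proof}

\subsection{Schemes from Tensor Products}

\begin{lemma}\label{lem:tensor}
For $d\ge2$ and $K=2^\kappa$ with $\kappa\ge1$, one can compute in time $\poly(d,\kappa)$ a $K$-scheme on $\F_2^{d^3}$ of length $q=O(d^4\kappa)$ and width at most $d^2((\kappa+1)\log q+3)$.
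\end{lemma}

\begin{proof}
Let $Y=\F_2^d$ and $X=Y\otimes Y\otimes Y$. Set $\delta=1/(1200d)$ and $\eps=\delta/(4d^2)$. Corollary~\ref{cor:guv} gives a $(2K,\eps)$-lossless list $(R_j)$ in $Y$ of length $q=O(d^4\kappa)$ and codimension at most $(\kappa+1)\log q$. Put $U_j=R_j\otimes Y\otimes Y$. This list is $(2K,2\eps d^2)$-lossless by Fact~\ref{fact:lossless}(v).

Given $I\subseteq[d]^3$ with $|I|\le3$, let $R^1_j$ consist of the vectors in $R_j$ that vanish at the first index of every triple in $I$. Let $R^2_j=R^3_j=R_j$, and define
\[
W^1_{I,j}=R^1_j\otimes Y\otimes Y,\qquad W^2_{I,j}=Y\otimes R^2_j\otimes Y,\qquad W^3_{I,j}=Y\otimes Y\otimes R^3_j .
\]
These have the stated codimension. Also $W^1_{I,j}\subseteq U_j$, and its vectors vanish on $I$. It remains to verify the atlas properties. We use only that each list $(R^a_j)_j$ is $(2K,\eps)$-lossless, so by symmetry we may take $(a,b,c)=(1,2,3)$.

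\lead{Isolation.}
The space $X/A=(Y/R^1_i)\otimes Y\otimes Y$ is a direct sum of at most $d^2$ copies of the second factor. Dividing by $B_j$ divides each copy by $R^2_j$. By Fact~\ref{fact:lossless}(v), this keeps at least a $1-2\eps d^2$ fraction of the points of $S$ distinct in expectation. For each fixed $j$, the same reasoning applies to dividing $X/(A+B_j)$ by $C_k$. The total loss is at most $4\eps d^2=\delta$.

\lead{Lifting.}
Choose linear maps $g_j,h_k:Y\to Y$ with kernels $R^2_j$ and $R^3_k$. Put $\beta_j=\Id\otimes g_j\otimes\Id$ and $\gamma_k=\Id\otimes\Id\otimes h_k$. These maps commute and have kernels $B_j$ and $C_k$. A coherent pair therefore satisfies $\beta_j\gamma_ky_j=\beta_j\gamma_kz_k$.

Call $k$ \emph{typical} if $(j,k)$ is coherent for all but at most $60\delta q$ indices $j$. By Markov's inequality, at least $0.9q$ indices $k$ are typical. By Fact~\ref{fact:lossless}(ii), a nonzero vector lies in at most $2\eps q$ of the spaces $R^3_k$. Hence there are typical indices $k_1,\dots,k_r$, with $r\le d$, whose spaces $R^3_{k_l}$ have trivial intersection. So $\sum_lf_lh_{k_l}=\Id$ for some linear maps $f_l:Y\to Y$. Put $\lambda_l=\Id\otimes\Id\otimes f_l$ and
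\[
x=\sum_{l=1}^r\lambda_l\gamma_{k_l}z_{k_l}.
\]
All but at most $60\delta dq=q/20$ indices $j$ are coherent with every $k_l$. For these $j$,
\[
\beta_jx=\sum_l\lambda_l\gamma_{k_l}\beta_jz_{k_l}=\sum_l\lambda_l\gamma_{k_l}\beta_jy_j=\beta_jy_j ,
\]
which means that $x-y_j\in B_j$.

Now let $k$ be typical, and put $w=\gamma_k(x-z_k)$. For all but at most $q/20+60\delta q\le q/10$ indices $j$, we have $\beta_jw=\beta_j\gamma_k(y_j-z_k)=0$. If $w$ were nonzero, it would have a nonzero fiber along the second axis. That fiber would lie in at least $0.9q$ of the spaces $R^2_j$, contradicting Fact~\ref{fact:lossless}(ii). So $w=0$, and $x-z_k\in C_k$ for every typical $k$.
\end{proof}

\subsection{Schemes from Small Kernels}

The tensor scheme makes no progress once $D$ is comparable to $\kappa^3$. To go further we divide by subspaces whose dimension is a fraction of the excess $D-\kappa$. A single lossless list can then serve three times.

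\begin{lemma}\label{lem:thin}
There is a constant $c_1$ such that the following holds. Let $K=2^\kappa$ with $\kappa\ge1$, and let $D=\kappa+\Delta\ge3$ with $\Delta\ge c_1\log D$. One can compute in time $2^{O(\log^3D)}$ a $K$-scheme on $\F_2^D$ of length $2^{O(\log^3D)}$ and width at most $\kappa+0.8\Delta$.
\end{lemma}

\begin{proof}
Put $r=\lfloor\Delta/4\rfloor$, $t=\kappa+2r+1$, $\eps=1/400$ and $\delta=2\eps$. Let $(U_j)$ be the $(2^t,\eps)$-lossless list from Lemma~\ref{lem:tight}. For $c_1$ large enough we have $\Delta\ge20$, $t\le D$, and
\[
\dim U_j\ge\Delta/2-1-O(\log D)\ge r+3 .
\]
Given $I$, choose an $r$-dimensional subspace $W_j\subseteq U_j$ whose vectors vanish on $I$. Take all three lists of the atlas to be $(W_j)$. This list is $(2^t,\eps)$-lossless by Fact~\ref{fact:lossless}(iv). Its codimension is $D-r\le\kappa+0.8\Delta$.

\lead{Isolation.}
Both $A$ and $A+B_j$ have at most $2^{2r}$ elements, and $K2^{2r}\le2^t$. Apply Fact~\ref{fact:lossless}(iii) first with $U=A$, and then, for each $j$, with $U=A+B_j$. This gives
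\[
\E_{j,k}|S/(A+B_j+C_k)|\ge(1-\eps)^2|S|\ge(1-\delta)|S| .
\]

\lead{Lifting.}
Apply Fact~\ref{fact:lossless}(ii) to the same two subspaces. It shows that the sum $A+B_j+C_k$ is direct for all but a $4\eps=2\delta$ fraction of the pairs $(j,k)$.

Whenever $y-y_j\in A+B_j$, choose $u_j\in A$ with $y+u_j-y_j\in B_j$. Whenever $y-z_k\in A+C_k$, choose $v_k\in A$ with $y+v_k-z_k\in C_k$. For a coherent pair, both are defined and $u_j-v_k\in A\cap(B_j+C_k)$. If the sum is also direct, then $u_j=v_k$. Thus $u_j=v_k$ for at least a $1-8\delta$ fraction of the pairs.

Let $P(u)$ be the fraction of indices $j$ with $u_j=u$, and $P'(u)$ the fraction of indices $k$ with $v_k=u$. Then $\sum_uP(u)P'(u)\ge1-8\delta$, so some $u$ has $P(u)\ge1-8\delta$. For this $u$, the sum is at most $P'(u)+1-P(u)$, and hence $P'(u)\ge1-16\delta>0.9$. Take $x=y+u$.
\end{proof}

\subsection{Putting the Rounds Together}

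\begin{proof}[Proof of Theorem~\ref{thm:narrow}]
Let $D_0$ be the initial bound on the width, and let $D$ denote the current bound.

\lead{Tensor rounds.}
While $D>\kappa^{12}$, put $d=\lceil D^{1/3}\rceil$ and apply Lemma~\ref{lem:round} with the scheme on $\F_2^{d^3}$ from Lemma~\ref{lem:tensor}. The new width is
\[
O(D^{2/3}\kappa\log D)=O(D^{3/4}\log D),
\]
which is at most $D^{4/5}$ if $\kappa_0$ is large enough. The size is multiplied by $D^{O(1)}$. Over all these rounds, the size is multiplied by at most
\[
\prod_{i\ge0}D_0^{O((4/5)^i)}=D_0^{O(1)} .
\]

\lead{Small-kernel rounds.}
Now $D\le\kappa^{12}$. While $D-\kappa\ge12c_1\log\kappa$, apply Lemma~\ref{lem:round} with the scheme from Lemma~\ref{lem:thin}. Each round multiplies $D-\kappa$ by at most $0.8$, so there are $O(\log\kappa)$ rounds. Each round multiplies the size by $2^{O(\log^3\kappa)}$.

The final diagram has width $\kappa+O(\log\kappa)$ and size $z\cdot D_0^{O(1)}\cdot2^{O(\log^4\kappa)}$. By transitivity it $K$-simulates the original diagram. The time bound follows from those of the three lemmas.
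\end{proof}

\begin{thebibliography}{CRVW02}\small

\bibitem[AR05]{AR05} D.~Aharonov and O.~Regev. Lattice problems in NP $\cap$ coNP. \emph{J. ACM} 52(5), 2005.

\bibitem[BGLR25]{BGLR25} V.~Bhattiprolu, V.~Guruswami, E.~Lee, and X.~Ren. Inapproximability of finding sparse vectors in codes, subspaces, and lattices. \emph{FOCS}, 2025. arXiv:2410.02636.

\bibitem[BK02]{BK02} P.~Berman and M.~Karpinski. Approximating minimum unsatisfiability of linear equations. \emph{SODA}, 2002.

\bibitem[BS06]{BS06} E.~Ben-Sasson and M.~Sudan. Robust locally testable codes and products of codes. \emph{Random Structures \& Algorithms} 28(4), 2006.

\bibitem[CDS12]{CDS12} M.~Cheraghchi, F.~Didier, and A.~Shokrollahi. Invertible extractors and wiretap protocols. \emph{IEEE Trans. Inform. Theory} 58(2), 2012. arXiv:0901.2120.

\bibitem[Che11]{Che11} M.~Cheraghchi. \emph{Applications of Derandomization Theory in Coding}. PhD thesis, EPFL. arXiv:1107.4709, 2011.

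\bibitem[CRVW02]{CRVW02} M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson. Randomness conductors and constant-degree lossless expanders. \emph{STOC}, 2002.

\bibitem[CW12]{CW12} Q.~Cheng and D.~Wan. A deterministic reduction for the gap minimum distance problem. \emph{IEEE Trans. Inform. Theory} 58(11), 2012.

\bibitem[DKRS03]{DKRS03} I.~Dinur, G.~Kindler, R.~Raz, and S.~Safra. Approximating CVP to within almost-polynomial factors is NP-hard. \emph{Combinatorica} 23(2), 2003.

\bibitem[DMS03]{DMS03} I.~Dumer, D.~Micciancio, and M.~Sudan. Hardness of approximating the minimum distance of a linear code. \emph{IEEE Trans. Inform. Theory} 49(1), 2003.

\bibitem[Gao26]{Gao26} S.~Gao. Mathematics and efficiency of Song's CVP hardness reduction. arXiv:2610.39211, 2026.

\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM} 56(4), 2009.

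\bibitem[HS26a]{HS26a} I.~M. Hair and A.~Sahai. Polynomial-factor deterministic NP-hardness for SVP in every $\ell_p$ norm with $p>2$. arXiv:2608.14529, 2026.

\bibitem[HS26b]{HS26b} I.~M. Hair and A.~Sahai. Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more. arXiv:2612.12869, 2026.

\bibitem[Kho05]{Kho05} S.~Khot. Hardness of approximating the shortest vector problem in lattices. \emph{J. ACM} 52(5), 2005.

\bibitem[KT22]{KT22} I.~Kalev and A.~Ta-Shma. Unbalanced expanders from multiplicity codes. \emph{RANDOM}, 2022.

\bibitem[RR99]{RR99} R.~Raz and O.~Reingold. On recycling the randomness of states in space bounded computation. \emph{STOC}, 1999.

\bibitem[RRV02]{RRV02} R.~Raz, O.~Reingold, and S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. System Sci.} 65(1), 2002.

\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.

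\bibitem[SS96]{SS96} M.~Sipser and D.~Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory} 42(6), 1996.

\bibitem[Tre01]{Tre01} L.~Trevisan. Extractors and pseudorandom generators. \emph{J. ACM} 48(4), 2001.

\bibitem[Wan26]{Wan26} D.~Wan. Euclidean SVP is deterministically NP-hard to approximate within any constant factor. arXiv:2608.12664, 2026.

\end{thebibliography}

\appendix

\section{Normal Form for Diagrams}\label{app:normal}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
We make four changes, in this order.
\begin{enumerate}
\item Identify each $X_v$ with a coordinate subspace of $\F_2^D$, and let $P_v$ be the projection onto it. Let $v$ carry $\F_2^D$. Precompose with $P_v$ the map of every clause at $v$ and of every arrow leaving $v$, and add the arrow $(v,v,P_v)$. The equation $(P_v)_*\mu_v=\mu_v$ holds exactly when $\mu_v$ is supported on $X_v$.

\item For each clause $(v,F,b)$, choose an invertible $T$ such that $FT^{-1}$ depends only on the first three coordinates. Replace the clause by a new node $v'$, the arrow $(v,v',T)$, and the clause $(v',FT^{-1},b)$. Since $T$ is a bijection, this imposes the same condition on $\mu_v$.

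\item By Gaussian elimination, every linear map on $\F_2^D$ is a product of $O(D^2)$ elementary maps. (A swap of coordinates is a product of three transvections.) Replace each arrow by a path of at least two elementary arrows through new nodes.

\item Replace each node that takes part in $t\ge2$ constraints by a path of $t$ copies joined by identity arrows. Attach one of the constraints to each copy.
\end{enumerate}
The result has size $O(zD^2)$ and satisfies (i) and (ii). At each step, a labeling of the old diagram extends to the new one. A solution of the new diagram restricts to a solution of the old one of no greater weight, keeping one copy of each node in step 4. All the discarded measures are pushforwards of the retained ones, so a nonzero solution restricts to a nonzero solution.
\end{proof}

\section{Properties of Lossless Lists}\label{app:lossless}

\begin{proof}[Proof of Fact~\ref{fact:lossless}]
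By \eqref{eq:iso} and averaging:
\begin{quote}
$(*)$\quad Every nonempty $S$ with $|S|\le K$ has a point that is isolated modulo $W_j$ with probability at least $1-2\eps$ over $j$.
\end{quote}

(i) If $\mu\ne0$, apply $(*)$ to $\supp\mu$. Some point is isolated for some $j$, and then $\mu/W_j\ne0$.

(ii) If $U\cap W_j\ne0$, then the image of $U$ in $X/W_j$ has at most $|U|/2$ points. Apply the definition with $S=U$.

(iii) Let $\tilde S\subseteq X$ be the preimage of $S$, so that $|\tilde S|=|S||U|$. A coset of $U+W_j$ contains at most $|U|$ cosets of $W_j$. Hence $|\tilde S/W_j|\le|U|\cdot|S/(U+W_j)|$. Now take expectations.

(iv) Shrinking $W_j$ cannot decrease $|S/W_j|$.

(v) Let $S\subseteq X^{\oplus B}$ be nonempty with $|S|\le K$. We choose $x=(x_1,\dots,x_B)\in S$ one block at a time. Let $T_b$ be the set of $b$-th blocks of those points of $S$ that begin with $x_1,\dots,x_{b-1}$, and let $x_b\in T_b$ be the point given by $(*)$. With probability at least $1-2\eps B$, each $x_b$ is isolated in $T_b$ modulo $W_j$. In that event $x$ is isolated in $S$ modulo $W_j^{\oplus B}$, as one sees by looking at the first block where another point differs from $x$. Thus
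\[
\E_j|S/W_j^{\oplus B}|\ge\E_j|(S\setminus\{x\})/W_j^{\oplus B}|+1-2\eps B,
\]
and the claim follows by induction on $|S|$.
\end{proof}

\section{Inapproximability of NCP and CVP}\label{app:ncp}

We state the nearest codeword problem NCP($\F$) in syndrome form: given a solvable system $M'x=b$ over $\F$, minimize $\|x\|_0$. The closest vector problem CVP$_p$ asks for the $\ell_p$ distance from a target to a lattice.

\begin{theorem}
Let $\F$ be $\R$ or a fixed finite field. The three factors of Theorem~\ref{thm:mdp} hold for NCP($\F$), and the three factors of Theorem~\ref{thm:svp} hold for CVP$_p$, under the same assumptions.
\end{theorem}

\begin{proof}
Fix a node $v$ in the construction of Section~\ref{sec:reduction}. Add the equation $\sum_y\mu_v(y)=1$ to the system $Mx=0$, and write the result as $M'x=b$. The Boolean vector from the completeness case still satisfies it. Every solution over $\F$ is a nonzero kernel vector of $M$, so it has weight greater than $K$ when $\Phi$ is unsatisfiable. If the system has no solution at all, we know that $\Phi$ is unsatisfiable. This gives the gap $K/s$ for NCP($\F$).

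For CVP$_p$, let $L=\{x\in\Z^N:M'x\equiv0\pmod2\}$, and let the target be any $t\in\{0,1\}^N$ with $M't\equiv b\pmod2$. Again, $\Phi$ is unsatisfiable if there is no such $t$. If $\Phi$ is satisfiable, the coset $t+L$ contains a Boolean vector of weight $s$. If not, every vector in $t+L$ has more than $K$ odd entries. The estimates in the proof of Theorem~\ref{thm:svp} now apply unchanged, where for $p>2$ we multiply both $L$ and $t$ by $H$.
\end{proof}

\end{document}
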